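\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ls}{\lesssim}
\newcommand{\Tail}{\operatorname{Tail}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{\sc Regularity of $n/p$-Harmonic Maps into Manifolds for every $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study critical points of the scale invariant energy
\[
\mathcal L_s(u)=\int_{\R^n}|(-\Delta)^{s/2}u|^p\,dx,\qquad p=n/s,
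\]
among maps into a closed manifold $\cN\subset\R^m$. Their H\"older continuity was proved by Da Lio for $p=2$ and odd $n$, and by Da Lio and Schikorra for $p\le2$. We prove that $(-\Delta)^{s/2}u\in L^\infty_{loc}$ for every $p>2$, for an arbitrary target and with no additional integrability. H\"older continuity therefore holds in the whole range $0<s<n$. The same argument shows that, for $n\ge3$, weakly $n$-harmonic maps into any closed manifold and weak solutions of $H$-systems with bounded Lipschitz $H$ are locally Lipschitz. The proof combines a commutator estimate, the choice of an extremal ball, and an approximate Pohozaev identity.
\end{abstract}
{\small{\bf Key words.} Fractional harmonic maps, $n$-harmonic maps, regularity of solutions, commutator estimates, Pohozaev identity.}\par
{\small{\bf MSC 2020.} 58E20, 35B65, 35J92, 35R11.}

\section{Introduction}
Let $\cN\subset\R^m$ be a smooth compact submanifold without boundary. In \cite{DL} Da Lio proved that, for odd $n>1$, the critical points of $\int_{\R^n}|(-\Delta)^{n/4}u|^2$ among $\cN$-valued maps are H\"older continuous. This extended her work with Rivi\`ere on the case $n=1$ \cite{DLR1,DLR2}. That energy is the member $s=n/2$ of the scale invariant family
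\begin{equation}
\mathcal L_s(u)=\int_{\R^n}|(-\Delta)^{s/2}u|^p\,dx,\qquad 0<s<n,\quad p=n/s .
\end{equation}
Denote by $\dot H^{s,p}(\R^n,\cN)$ the set of measurable maps $u\colon\R^n\to\cN$ with $(-\Delta)^{s/2}u\in L^p$, and by $P(z)$ the orthogonal projection onto $T_z\cN$. Such a map is \emph{weakly $n/p$-harmonic} in an open set $\Omega$ if it solves the Euler--Lagrange equation
\begin{equation}\label{EL}
\int_{\R^n}|(-\Delta)^{s/2}u|^{p-2}(-\Delta)^{s/2}u\cdot(-\Delta)^{s/2}(P(u)\varphi)\,dx=0
\end{equation}
for all $\varphi\in C_c^\infty(\Omega,\R^m)$.

The most general result so far is due to Da Lio and Schikorra \cite[Theorems 1.1 and 1.2]{DS2}. Solutions of \eqref{EL} in $\R^n$ are locally H\"older continuous if $p\le2$. For $p>2$ the same holds \emph{provided} that $(-\Delta)^{s/2}u$ lies in the Lorentz space $L^{(p,2)}$. They left open whether this hypothesis is needed. Our main result removes it.

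\begin{Theorem}\label{main}
Let $n\ge1$, $0<s<n/2$ and $p=n/s$. If $u\in\dot H^{s,p}(\R^n,\cN)$ is weakly $n/p$-harmonic in $\Omega$, then $(-\Delta)^{s/2}u\in L^\infty_{loc}(\Omega)$. In particular $u\in C^{0,\alpha}_{loc}(\Omega)$ for every $\alpha<\min\{s,1\}$.
\end{Theorem}

Together with the case $p\le2$, which we quote from \cite{DS2}, this gives the whole range.

\begin{Corollary}
For every $n\ge1$, every $0<s<n$ and every $\cN$, weakly $n/p$-harmonic maps in $\R^n$ are locally H\"older continuous.
\end{Corollary}

The proof also applies with $\nabla$ in place of $(-\Delta)^{s/2}$. It then settles the two regularity problems surveyed in \cite{SS}.

\begin{Theorem}\label{nharm}
Let $n\ge3$ and let $u\in W^{1,n}(\Omega,\cN)$ be weakly $n$-harmonic, that is, $\int|\nabla u|^{n-2}\nabla u\cdot\nabla(P(u)\varphi)=0$ for all $\varphi\in C_c^\infty(\Omega,\R^m)$. Then $u$ is locally Lipschitz.
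\end{Theorem}

\begin{Theorem}\label{Hsys}
Let $n\ge3$ and let $H\colon\R^{n+1}\to\R$ be bounded and Lipschitz. Every weak solution $u\in W^{1,n}(\Omega,\R^{n+1})$ of
$-\dv(|\nabla u|^{n-2}\nabla u)=H(u)\,\partial_1u\times\dots\times\partial_nu$
is locally Lipschitz.
\end{Theorem}

We add some comments on the method. The proofs in \cite{DL,DLR2,DS2} pass to a system with an antisymmetric potential, in the spirit of \cite{Riv}. For the $n$-Laplacian with $n\ge3$, such systems have discontinuous solutions \cite{MS2,Sg}. Heuristically, a singularity looks like $b\,e\log|x|$, where $e$ is a unit vector and the amplitude $b$ varies slowly. A good gauge shows that the flux $b^{p-1}$ changes by $O(b^{p+1})$ per dyadic scale. This allows $b\simeq|\log|x||^{-1/2}$, which has finite energy exactly when $p>2$. A Pohozaev identity would force $b$ to be constant, but no such identity is known a priori for weak solutions.

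We proceed in three steps.
\begin{enumerate}
\item The gauge shows that a ball carrying a flux $F$ contains energy at least $c|F|^\theta$, for some $\theta<1$.
\item We choose a ball on which $|F|^\theta/\text{energy}$ is almost maximal. By strict concavity, its flux and its energy concentrate at a single point.
\item We follow this point down to the scale at which a fraction $\delta$ of the energy has been left behind. By maximality, the flux has then dropped by a fraction at least $c\delta$. Maximality also implies that other singularities are sparse along the way. This yields a Pohozaev identity with error $o(\delta)$, and hence a contradiction.
\end{enumerate}
The argument is qualitative: constants may depend on $u$.

We close with the related literature. The case $p=2$ in all dimensions is also treated in \cite{Sch}, and spherical targets for all $p$ in \cite{DS1}. For $n=2$, the analogue of Theorem \ref{nharm} is H\'elein's theorem \cite{Hel}. For $n\ge3$, continuity was known for homogeneous targets \cite{TW}, for isolated singularities \cite{DF}, and under additional differentiability \cite{MPS} or Lorentz integrability \cite{MS1}. See \cite{SS,Kol} for $H$-systems.

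Several of our tools are borrowed. The gauge is a version of H\'elein's moving frame, built scale by scale as in Tao's work on wave maps \cite{Tao}. The use of concavity goes back to Lions \cite{Lions}, and the use of a Pohozaev identity to remove a singularity to \cite{SU,DF}. We also use Hedberg's splitting \cite{Hed}, Lipschitz truncation below the natural exponent \cite{AF,Lew}, and comparison arguments in the style of \cite{DHM,KM}.

\medskip
The paper has the following structure.

- Section \ref{prelim} fixes the notation and collects standard facts.

- Section \ref{euler} derives a stopping time estimate from the Euler equation.

- Section \ref{conc} proves the theorems, assuming that the flux is almost conserved in a neck.

- Section \ref{neck} proves this conservation.

- Appendices \ref{comm} and \ref{approx} contain the commutator estimates and a comparison lemma for the $n$-Laplacian.

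\section{Preliminaries: notation and function spaces}\label{prelim}
We treat two cases together.
\begin{itemize}
\item[(F)] $D=(-\Delta)^{s/2}$, and $u$ is as in Theorem \ref{main}.
\item[(L)] $D=\nabla$, $s=1$, $p=n$, and $u$ is as in Theorem \ref{nharm}. We shrink $\Omega$ and cut off $u$ outside it, so that $u\in W^{1,n}\cap L^\infty(\R^n)$.
\end{itemize}
Let $\pi$ and $P$ be smooth compactly supported maps on $\R^m$ such that, near $\cN$, $\pi$ is the nearest point projection and $P(z)$ is the projection onto $T_{\pi(z)}\cN$. The derivative $\pi'$ equals $P$ on $\cN$. Put $P^\perp=I-P$ and
\[
w=Du,\qquad V=|w|^{p-2}w,\qquad E(X)=\int_X|w|^p .
\]
Put $U=P(u)V$ in case (F) and $U=V$ in case (L). By mollification and weak convergence, the equation extends to
\begin{equation}\label{eq}
\int V\cdot D\varphi=0\quad\text{if $\varphi\in H^{s,p}\cap L^\infty$ has compact support in $\Omega$ and $\varphi=P(u)\varphi$.}
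\end{equation}
In case (L) we also have, in $\Omega$,
\begin{equation}\label{eqL}
-\dv V=f,\qquad |f|\ls|\nabla u|^n,\qquad f\cdot\partial_\beta u=0\quad(1\le\beta\le n).
\end{equation}

Implicit constants may depend on $n,s,\cN,u$ and on fixed exponents. The notation $X\ls Y^{1-}$ means that $X\le C_\alpha Y^{1-\alpha}$ for every small $\alpha>0$. We write $\cM$ for the maximal operator, $I_sg=c_s|x|^{s-n}*g$ for the Riesz potential, and $L$ for a fixed integer greater than $s$. A cutoff is \emph{adapted} to a ball of radius $\rho$ if it is supported there and its derivatives of order $l$ are $O(\rho^{-l})$.

\subsection*{Standard facts}
Let $\Tail(g)=\int|g|(1+|x|)^{-n-s}$. A family of functions is \emph{tame} on a ball if each derivative, including the one of order zero, is uniformly bounded there. For $\epsilon\ls1$, a function is \emph{$\epsilon$-regular} in a space $X$ if it is the sum of a tame function and a function of $X$-norm $O(\epsilon)$. Below, $1<t<\infty$, and (S1)--(S3) concern case (F). For (S4) see \cite{RS}.

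\begin{itemize}
\item[(S1)] If $g$ is supported in $B_1$, then $|\nabla^lDg(x)|\ls\|g\|_{1}|x|^{-n-s-l}$ for $|x|\ge2$.
\item[(S2)] (Interior ellipticity.) Let $\Tail(g)\ls1$. If $g$ is $\epsilon$-regular in $H^{\sigma+s,t}$ on a ball, then $Dg$ is $\epsilon$-regular in $H^{\sigma,t}$ on any smaller ball. The converse holds too, because $g-I_s(\zeta Dg)$ is tame in the interior of $\{\zeta=1\}$ for a cutoff $\zeta$.
\item[(S3)] Let $g$ be supported in $B(y,\rho)$, and let $\zeta$ be adapted to $B(y,4\rho)$ with $\zeta=1$ on $B(y,2\rho)$. Then $D(\zeta I_sg)=g+R$, where
\[
|R(x)|\ls\rho^{-n}\|g\|_1(1+|x-y|/\rho)^{-n-s}.
\]
This follows from (S1) far from $y$, and from $R=-D((1-\zeta)I_sg)$ near $y$.
\item[(S4)] On a ball, $H^{s,t}\cap L^\infty$ is an algebra, stable under composition with smooth functions. Functions in $C^L$, and functions in $H^{s,Q}$ with $Q>p$ and $Q\ge t$, are multipliers of $H^{s,t}$.
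\item[(S5)] If $g$ is tame on a ball $B$ and $|\int g\psi|\le\epsilon\|\psi\|_{C^L}$ for all $\psi\in C_c^\infty(B)$, then every derivative of $g$ is $O(\epsilon^{1-})$ on smaller balls. To see this, convolve with a kernel having many vanishing moments.
\item[(S6)] If $|\nabla^lf_j|\le2^{jl}g_j$ for $0\le l\le L$, then $\sum_jDf_j$ converges in $L^t$, with norm $\ls\|(\sum_j4^{js}g_j^2)^{1/2}\|_t$. Indeed, the Littlewood--Paley piece of $f_j$ at frequency $2^k$ is $\ls\min\{1,2^{(j-k)L}\}\cM g_j$, and the Fefferman--Stein inequality applies.
\end{itemize}

\subsection*{Size and flux of a ball}
Fix $q$ with $\max\{2,p-1\}<q<p$. In case (L), take $q$ as close to $n$ as Lemma \ref{comparison} requires. Put $r=q/(p-1)$, so that $1<r<p'$ and $r'>p$. Let $\cT(x,\rho)$ be the set of $\psi$ supported in $\overline B(x,\rho)$ with $\rho^{s-n/r'}\|D\psi\|_{r'}\le1$. These functions are uniformly bounded. Define
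\begin{gather*}
M(x,\rho)=1+\sup_{R\ge\rho}\Big(\fint_{B(x,R)}|V|^r\Big)^{1/r},\qquad T(x,\rho)=\rho^{n-s}M(x,\rho),\\
\Phi(x,\rho)=\sup_{\psi\in\cT(x,\rho)}\int U\cdot D\psi .
\end{gather*}
We often rescale a ball to $B_1$. This preserves $E$ and the equation, and $T,\Phi$ then keep their values on the corresponding original balls.

By H\"older's inequality and (S1), $\Phi(x,\rho)\ls T(x,\rho)$ and $|\int V\cdot D\psi|\ls T(x,\rho)$ for $\psi\in\cT(x,\rho)$. The values of $T$ on intersecting balls of comparable radii are comparable. Since $w\in L^p$, we have $\sup_xT(x,\rho)\to0$ as $\rho\to0$. Finally, if $\chi$ is adapted to a ball of radius $\rho$, scaling, (S2) and (S4) give
\begin{equation}\label{cut}
\rho^{s-n/\tau}\|D(\chi\psi)\|_{\tau}\ls\|\psi\|_\infty+\rho^{s-n/r'}\|D\psi\|_{r'}\qquad(1<\tau\le r').
\end{equation}

\subsection*{Littlewood--Paley quantities}
Let $u_j=S_ju$ be the smooth projection of $u$ to frequencies $\ls2^j$, and let $\Delta_j=S_{j+1}-S_j$. Put $G=(\cM|w|^2)^{1/2}$ and
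\[
a_j(x)=2^{-js}\Big(\int\frac{2^{jn}|w(y)|^2\,dy}{(1+2^j|x-y|)^{n+1}}\Big)^{1/2}.
\]
Then $a_j(x)\ls\min\{1,\,T(x,2^{-j})^{1/(p-1)},\,2^{-js}G(x)\}$. Since $\Delta_ju$ is $2^{-js}$ times the convolution of $w$ with a Schwartz kernel at scale $2^{-j}$,
\begin{equation}\label{LP}
\sup_{B(x,2^{3-j})}|\nabla^l\Delta_ju|\ls2^{jl}a_j(x),\qquad
\Big(\fint_{B(x,2^{3-k})}|\Delta_ju|^2\Big)^{1/2}\ls2^{(k-j)s}a_k(x)\quad(k\le j).
\end{equation}
Summing these bounds gives
\begin{equation}\label{osc}
\fint_{B(x,2^{-j})}|u-u_j(x)|\ls\sum_{k\le j}2^{k-j}a_k(x).
\end{equation}
Suppose that, after rescaling, $B_1\subset\Omega$ and $T(0,1)\ls T_*=b^{p-1}\le1$. Then $a_k\ls\min\{1,2^{-ks}b\}$ on $B_3$ for $k\le0$. By \eqref{osc} there is $c\in\cN$ with $\fint_{B_R}|u-c|\ls(R^sb)^{\kappa_1}$ for $R\ge1$, where $\kappa_1=\frac12\min\{1,1/s\}$. As $u$ is bounded, H\"older's inequality gives an exponent $\kappa_0>0$ such that
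\begin{equation}\label{tails}
b+\Tail(u-c)\ls T_*^{\kappa_0},\qquad \Tail(|V||u-c|)\ls T_*^{1+\kappa_0}.
\end{equation}

\section{The Euler equation and a stopping time estimate}\label{euler}
The following regularity by compensation result is proved in Appendix \ref{comm}.

\begin{Proposition}\label{gauge}
There is $0<\kappa\le\min\{\kappa_0,\frac12\}$ with the following property. If $B(x,4\rho)\subset\Omega$, $T=T(x,\rho)$ is small, and $E=E(B(x,4\rho))\le T^{1/2}$, then
\begin{equation}\label{gaugeest}
\Phi(x,\rho)\ls T^\kappa(E+T).
\end{equation}
Moreover, in case (F), for every $\alpha>0$ there is $C_\alpha$ such that
\begin{equation}\label{normal}
|P^\perp(u)w|\le\alpha G+C_\alpha\quad\text{a.e. in }\R^n .
\end{equation}
\end{Proposition}

Next we show that $\Phi$ controls $T$.

\begin{Proposition}\label{pot}
{\rm(a)} There is $\vartheta\in(0,1)$ such that $T(x,\vartheta\rho)\le\frac12T(x,\rho)+C\Phi(x,\rho)$.

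{\rm(b)} Let $\varepsilon>0$. Suppose that $T(x,\rho_0)\ls T_*$, and that $\Phi(x,\rho)\ls T_*(\rho/\rho_0)^{n-s+\varepsilon}$ for all $\rho=2^{-k}\rho_0\in(\rho_1,\rho_0]$. Then $T(x,\rho)\ls T_*(\rho/\rho_0)^{n-s}$ for all $\rho\ge\rho_1$, $\rho>0$.
\end{Proposition}

\begin{proof}
Case (L) is treated in Appendix \ref{approx}. In case (F), let $R=2^{-k_0-2}\rho_0$, and let $g$ be supported in $B(x,R)$ with $\fint|g|^{r'}\le1$. Apply (S3) with radius $2^kR$ for $0\le k\le k_0$, and write $\psi_k=\zeta_kI_sg$ and $D\psi_k=g+R_k$. With $\psi_{-1}=0$,
\[
g=\sum_{k=0}^{k_0}D(\psi_k-\psi_{k-1})-R_{k_0},\qquad \psi_k-\psi_{k-1}\in CR^n(2^kR)^{s-n}\,\cT(x,2^{k+2}R).
\]
Also $\int|U||R_{k_0}|\ls R^nM(x,\rho_0)$. By duality, this bounds $(\fint_{B(x,R)}|U|^r)^{1/r}$.

Now $|V|\ls|U|+|P^\perp(u)w|^{p-1}$, and $(\fint_{B(x,R)}G^q)^{1/r}\ls M(x,R)$ because $q>2$. We use \eqref{normal} with a small $\alpha$ and absorb the term containing $G$. This gives
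\[
M(x,\rho)\ls M(x,\rho_0)+\sum_{\rho<2^{-k}\rho_0\le\rho_0}(2^{-k}\rho_0)^{s-n}\Phi(x,2^{-k}\rho_0).
\]
Assertion (b) follows. So does (a), since $\Phi(x,\rho')\le(\rho/\rho')^{s-n/r'}\Phi(x,\rho)$ for $\rho'\le\rho$.
\end{proof}

Put $\theta=1-\kappa/2$. We call a ball \emph{active} if $\Phi\ge T^{1+\kappa/2}$ on it. Every small active ball with $B(x,4\rho)\subset\Omega$ satisfies
\begin{equation}\label{cost}
E(B(x,4\rho))\gtrsim\Phi(x,\rho)^\theta .
\end{equation}
This is clear if $E>T^{1/2}$. Otherwise the last term in \eqref{gaugeest} can be absorbed, and $E\gtrsim\Phi T^{-\kappa}\ge\Phi^{1-\kappa/(1+\kappa/2)}\gtrsim\Phi^\theta$. Hence, for a small ball $O\Subset\Omega$, the number
\[
K(O)=\sup\Big\{\frac{\Phi(x,\rho)^{1+\theta}}{T(x,\rho)\,E(B(x,4\rho))}:\ B(x,\rho)\text{ active},\ B(x,4\rho)\subset O\Big\}
\]
is finite. We set $K(O)=0$ if there is no such ball.

Fix $0<\varepsilon<\kappa(n-s)/2$ and $1<t<r$ such that $\beta_0:=\theta(n-s)+2\varepsilon<n/t-s$. Define $\gamma\in(0,1)$ by $(1+\gamma)\beta_0=n/t-s$.

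\begin{Proposition}\label{stop}
Let $B(x,4\rho)\subset O$ and $T(x,\rho)\ls T_*$, with $T_*$ small. Put $\mu=K(O)E(B(x,4\rho))/T_*^\theta$. Then
\begin{equation}\label{superlinear}
\Phi(x,\rho)\ls T_*(\mu^{1+\gamma}+T_*^\kappa).
\end{equation}
If $K(O)=0$, then $w$ is bounded on $B(x,3\rho)$.
\end{Proposition}

\begin{proof}
Rescale the ball to $B_1$ and put $b=T_*^{1/(p-1)}$.

{\bf Step 1: the stopping balls.}
For $y\in B_3$, let $\rho(y)$ be the largest dyadic $\rho\le1/4$ with $\Phi(y,\rho)>T_*\rho^{n-s+\varepsilon}$. Put $\rho(y)=0$ if there is none. By Proposition \ref{pot}(b),
\begin{equation}\label{good}
T(y,\rho)\ls T_*\rho^{n-s}\qquad\text{for }\rho\ge\rho(y).
\end{equation}
In particular $\cM|w|(y)\ls b$ if $\rho(y)=0$. If $\rho(y)>0$, then $B(y,\rho(y))$ is active, because $T_*$ is small and $\varepsilon<\kappa(n-s)/2$. This already proves the last assertion. The definition of $K(O)$ and \eqref{good} also give
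\[
T_*^\theta\rho(y)^{\beta_0}\ls K(O)\,E(B(y,4\rho(y))).
\]
By Vitali's lemma there are disjoint balls $B(y_i,4\rho_i)\subset B_4$, with $\rho_i=\rho(y_i)$ nonincreasing, such that the balls $B^i=B(y_i,20\rho_i)$ cover $\{\rho(y)>0\}$. Thus $\sum\rho_i^{\beta_0}\ls\mu$, and
\begin{equation}\label{omega}
\omega:=\sum_i\rho_i^{n/t-s}\ls\mu^{1+\gamma}.
\end{equation}
Both $\sum\rho_i^{n-s}$ and $(\sum\rho_i^n)^{1/r}$ are at most $\omega$.

Let $\Sigma=\bigcup4B^i$. Take $0\le\tilde\zeta_i\le1$ adapted to $8B^i$ and equal to $1$ on $4B^i$, and put
\[
\chi_i=\tilde\zeta_i\prod_{j<i}(1-\tilde\zeta_j),\qquad \xi_I=1-\sum_{i\le I}\chi_i=\prod_{i\le I}(1-\tilde\zeta_i),\qquad \xi=\lim_I\xi_I .
\]
Balls of the same radius have bounded overlap. Hence $\chi_i$ is adapted to $8B^i$ and $|\nabla^l\xi_I|\ls\rho_I^{-l}$. Also $\xi=0$ on $\Sigma$. From \eqref{good} and \eqref{cut},
\begin{equation}\label{bad}
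\|V\|_{L^r(\bigcup8B^i)}\ls T_*\omega,\qquad \sum_i\Big|\int V\cdot D(\chi_i\Psi)\Big|\ls T_*\omega\|\Psi\|_{H^{s,r'}} .
\end{equation}

{\bf Step 2: case (L).}
For $\psi\in\cT(0,1)$, \eqref{eqL} and dominated convergence give
\[
\int V\cdot\nabla\psi=\sum_i\int V\cdot\nabla(\chi_i\psi)+\int\xi f\cdot\psi .
\]
Since $|\xi f|\ls b^n=T_*b$ on $B_1$, \eqref{superlinear} follows.

{\bf Step 3: a truncation in case (F).}
Let $w_i$ be the restriction of $w$ to $B^i\setminus\bigcup_{j<i}B^j$. With $\zeta_i$ as in (S3) for $B^i$, put
\[
\hat u=u-\sum_i\zeta_iI_sw_i,\qquad \hat w=D\hat u,\qquad \hat V=|\hat w|^{p-2}\hat w .
\]
Then $\hat u=u$ outside $\Sigma$, and $\hat w=w-\sum w_i-\sum R_i$, where $|R_i|\ls b(1+|x-y_i|/\rho_i)^{-n-s}$. For any $g$ we have $\int|gR_i|\ls b\int_{B(y_i,\rho_i)}\cM g$, and these balls are disjoint. By duality, $\|\sum|R_i|\|_Q\ls b(\sum\rho_i^n)^{1/Q}$ for $1\le Q<\infty$. Together with (S2) and \eqref{bad}, this gives, for $c\in\cN$ and all $1<Q<\infty$,
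\begin{equation}\label{trunc}
\begin{gathered}
\|\hat w\|_{L^Q(B_3)}\ls b,\qquad \|\hat u-c\|_{H^{s,Q}(B_{5/2})}\ls b+\Tail(u-c),\\
\|u-\hat u\|_1+\|w-\hat w\|_1\ls b\,\omega,\qquad \|V-\hat V\|_{L^r(B_3)}\ls T_*\omega .
\end{gathered}
\end{equation}

We claim that, for $\psi$ supported in $B_2$,
\begin{equation}\label{tang}
\Big|\int V\cdot D(\pi'(\hat u)\psi)\Big|\ls T_*\omega\|\psi\|_{H^{s,r'}} .
\end{equation}
By \eqref{bad} it is enough to show that $\int V\cdot D(\xi_I\pi'(\hat u)\psi)\to0$. By \eqref{eq} we may replace $\pi'(\hat u)$ here by $\pi'(\hat u)-\pi'(u)=Y(u-\hat u)$, where $Y\in H^{s,p}\cap L^\infty(B_{5/2})$. Now $\xi_I(u-\hat u)=\xi_Ie_I$, with $e_I=\sum_{i>I}\zeta_iI_sw_i$. We have $\|De_I\|_p\ls1$ as above, and $\|e_I\|_p\ls\rho_I^s\|w\|_p$ by Young's inequality. So (S4), at scale $\rho_I$, gives
\[
\|D(\xi_Ie_I)\|_p\ls\|De_I\|_p+\rho_I^{-s}\|e_I\|_p\ls1 .
\]
The functions $\xi_Ie_I$ are also uniformly bounded on $B_{5/2}$, and they tend to $0$ in $L^p$. (If the family of balls is finite, the last one vanishes.) Hence $Y(\xi_Ie_I)\psi\rightharpoonup0$ in $H^{s,p}$, which proves \eqref{tang}.

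{\bf Step 4: conclusion in case (F).}
Let $c$ be as in \eqref{tails} and $\psi\in\cT(0,1)$. Then
\[
P(u)D\psi=D(\pi'(\hat u)\psi)-D\big((\pi'(\hat u)-\pi'(c))\psi\big)+(P(u)-P(c))D\psi .
\]
Integrate against $V$. The first term is $O(T_*\omega)$ by \eqref{tang}. The second is $O(T_*^{1+\kappa})$ by \eqref{trunc} and \eqref{tails}. The third is $O(T_*\omega)$ on $\Sigma$, by \eqref{bad}. It is $O(T_*^{1+\kappa})$ on $B_2\setminus\Sigma$, where $u=\hat u$, and also outside $B_2$, by (S1) and \eqref{tails}.
\end{proof}

\section{Concentration of the flux and proof of the theorems}\label{conc}
Fix $x_0\in\Omega$ and balls $O_k$ centred at $x_0$, with radii tending to $0$. If $K(O_k)=0$ for some large $k$, then $w$ is bounded near $x_0$ by Proposition \ref{stop}. We therefore assume that
\begin{equation}\label{absurd}
K_k:=K(O_k)>0\qquad\text{for all large }k,
\end{equation}
and we look for a contradiction. We pass to subsequences freely.

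Fix a radial cutoff $0\le\eta\le1$, supported in $B_{1/4}$ and equal to $1$ on $B_{1/8}$. The \emph{flux} of a ball is the vector
\[
F(x,\rho)=\int U\cdot D\big[\eta((\cdot-x)/\rho)\big]\in\R^m .
\]
It satisfies $|F(x,\rho)|\ls\Phi(x,\rho/4)$. We call a ball \emph{charged} if $|F|\ge c_0T$ on it, where $c_0$ is the constant of Lemma \ref{blow}(iii).

A \emph{blow-up} consists of a sequence of balls, each rescaled to $B_1$, numbers $T_k\to0$ and $\tilde K_k\gtrsim K_k$, and a domain $\mathcal O$, which is a ball centred at $0$ or $\R^n$. In the rescaled variables we put
\[
\sigma_k=\tilde K_kT_k^{-\theta}E,\qquad \lambda_k(\psi)=T_k^{-1}\int U\cdot D\psi .
\]
We require that $T(0,1)\ls T_k$, and that each compact subset of $\mathcal O$ eventually lies in $O_k$ and has bounded $\sigma_k$-measure.

\begin{Lemma}\label{blow}
Every blow-up has the following properties.
\begin{itemize}
\item[\rm(i)] Uniformly for $B(y,4\rho)$ in a compact subset of $\mathcal O$,
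\[
T(y,\rho)\ls T_k,\qquad \Phi(y,\rho)\ls T_k\big(\sigma_k(B(y,4\rho))^{1+\gamma}+T_k^\kappa\big).
\]
\item[\rm(ii)] Along a subsequence, $\sigma_k\rightharpoonup\sigma$ as measures, and $\lambda_k\to\lambda$ strongly in $H^{-s,r}_{loc}(\mathcal O)$. Here $\lambda=\sum_ic_i\delta_{z_i}$ is an atomic measure with $|c_i|\ls\sigma(\{z_i\})^{1+\gamma}$.
\item[\rm(iii)] There is $c_0>0$, independent of the blow-up, with the following property. If $c_i\neq0$ and $\rho$ is small, then $B(z_i,\rho)$ is charged for all large $k$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) On an inactive ball, $\Phi\le T^{1+\kappa/2}$. On an active one, $\Phi^{1+\theta}\ls T\,T_k^\theta$, by the definition of $K_k$. In both cases, Proposition \ref{pot}(a) gives $T(y,\vartheta\rho)\le\frac34T(y,\rho)+CT_k$ for large $k$. Iteration gives the first bound, and \eqref{superlinear} gives the second.

(ii) Split $\psi$ by a partition of unity adapted to balls $B$ of a small radius $h$. By (i) and \eqref{cut},
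\[
|\lambda_k(\psi)|\ls\sum_B\big(\sigma_k(4B)^{1+\gamma}+T_k^\kappa\big)\big(\|\psi\|_\infty+h^{s-n/r'}\|D\psi\|_{r'}\big).
\]
Suppose that $\psi_k\rightharpoonup0$ in $H^{s,r'}$, with supports in a fixed compact set. Then $\psi_k\to0$ uniformly. Letting $k\to\infty$ and then $h\to0$, we get $\lambda_k(\psi_k)\to0$. This proves strong compactness. For smooth $\psi$, the last factor can be replaced by $\sup_B|\psi|+O(h)$. As $\gamma>0$, the same two limits give $|\lambda(\psi)|\ls\sum_z\sigma(\{z\})^{1+\gamma}|\psi(z)|$.

(iii) By strong convergence, $\limsup_k\Phi(z_i,\rho)/T_k\ls|\lambda|(\overline B(z_i,\rho))$, and this is at most $2|c_i|$ for small $\rho$. Iterating Proposition \ref{pot}(a), we get $\limsup_kT(z_i,\rho)/T_k\le C|c_i|$ for all sufficiently small $\rho$, with $C$ independent of the blow-up. On the other hand, $\lim_kF(z_i,\rho)/T_k\to c_i$ as $\rho\to0$.
\end{proof}

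{\bf $\bullet$ An extremal ball.} Define
\[
K_k'=\sup\big\{|F(x,\rho)|^\theta/E(B(x,\rho)):\ B(x,\rho)\subset O_k\text{ charged}\big\}.
\]
If a small ball $B(x,\rho)$ is charged, then $B(x,\rho/4)$ is active. So $K_k'<\infty$ by \eqref{cost}.

We claim that $K_k'\gtrsim K_k$ along a subsequence. Take an active ball which realizes at least half of $K_k$, and let $T_k$ be the value of $T$ on it. With $T_*=T_k$ we have $\mu\le2(\Phi/T_k)^{1+\theta}$ in Proposition \ref{stop}. Hence
\[
\Phi/T_k\ls(\Phi/T_k)^{(1+\theta)(1+\gamma)}+T_k^\kappa .
\]
The last term is absorbed, because the ball is active. Therefore $\Phi\gtrsim T_k$. These balls form a blow-up with $\tilde K_k=K_k$ and $\mathcal O=B_4$. By strong convergence $\lambda\ne0$, so $\lambda$ has an atom. A fixed small ball around this atom is charged, has flux $\gtrsim T_k$, and has energy $\ls T_k^\theta/K_k$. This proves the claim.

From now on $\tilde K_k=K_k'$. Lemma \ref{blow}(iii) and the definition of $K'_k$ show that every blow-up satisfies the sharp inequality
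\begin{equation}\label{sharp}
|c_i|\le\sigma(\{z_i\})^{1/\theta}.
\end{equation}
Choose charged balls in $O_k$ whose ratio is $(1-o(1))K_k'$. Rescale them to $B_1$, and put $T_k=|F(0,1)|$ and $b=b_k=T_k^{1/(p-1)}$. This is a blow-up with $\mathcal O=B_1$, and $\sigma_k(B_1)\to1$. We restrict $\sigma_k$ to $B_1$. Then
\[
1=\Big|\sum_i\eta(z_i)c_i\Big|\le\sum_i\sigma(\{z_i\})^{1/\theta}\le\sigma(B_1)^{1/\theta}\le1 .
\]
Since $1/\theta>1$, it follows that $\sigma=\delta_{z_*}$ and $\lambda=c_*\delta_{z_*}$, with $|c_*|=1$ and $|z_*|\le1/4$.

\medskip
{\bf $\bullet$ The neck.} Let $\delta>0$ be small. Let $J=J_k$ be the largest integer for which some ball $B(y_k,2^{-J-5})$ has $\sigma_k$-measure at least $1-\delta$. It exists because $\sigma_k$ is absolutely continuous. Moreover $J\to\infty$ and $y_k\to z_*$. Move the origin to $y_k$ and put
\begin{gather*}
\cA_j=\{2^{-j-4}\le|x|\le2^{-j-2}\},\qquad \cA_j^*=\{2^{-j-5}\le|x|\le2^{-j-1}\},\\
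\mu_j=\sigma_k(\cA_j^*),\qquad F_j=F(0,2^{-j})/T_k .
\end{gather*}
Then, for large $k$,
\begin{equation}\label{neckdata}
\sum_{j=2}^J\mu_j\ls\delta,\qquad |F_2|=1+o(1).
\end{equation}
The bounds of Lemma \ref{blow}(i) hold uniformly in $B(0,1/4)$. Thus, for any $j_k\to\infty$, the balls $B(0,2^{-j_k})$ form a blow-up with the same $T_k$ and with $\mathcal O=\R^n$. We call it the \emph{blow-up at level} $j_k$.

The next result is proved in Section \ref{neck}.

\begin{Proposition}\label{conserv}
There is $C$, independent of $\delta$, such that for every small $\delta$ we have $|F_J|\ge1-C\delta^{1+\gamma/2}-o(1)$ along a subsequence.
\end{Proposition}

\begin{proof}[\bf Proof of Theorems \ref{main} and \ref{nharm}]
Consider the blow-up at level $J$. Its measure $\sigma$ has total mass at most $1$. By the maximality of $J$, each point has mass at most $1-\delta$. So \eqref{sharp} gives
\[
\lim|F_J|\le\sum_i\sigma(\{z_i\})^{1/\theta}\le(1-\delta)^{1/\theta-1}.
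\]
For small $\delta$ this contradicts Proposition \ref{conserv}. Hence \eqref{absurd} is false, and $w\in L^\infty_{loc}(\Omega)$. In case (F), the H\"older continuity follows from (S2) and the Sobolev embedding.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Hsys}]
In case (L), the manifold and the boundedness of $u$ are used only to obtain \eqref{eqL} and \eqref{gaugeest}. The $H$-system satisfies \eqref{eqL}, so it remains to check \eqref{gaugeest}.

Rescale to $B_1$, and let $\psi\in\cT(0,1)$ be scalar. Let $\mathcal J$ be the Jacobian of $n$ components of $u$, and let $\bar H$ be the mean of $H(u)$ on $B_4$. Jacobians lie in the Hardy space \cite{CLMS}, and $W^{1,n}\subset BMO$. After cutting off $u-u_{B_4}$, this gives
\[
\Big|\int\psi(H(u)-\bar H)\mathcal J\Big|\ls\|\nabla(\psi(H(u)-\bar H))\|_n\,E\ls E^{1+1/n}.
\]
An integration by parts gives $|\int\psi\mathcal J|\ls\big\||u-u_{B_4}||\nabla u|^{n-1}\big\|_{L^r(B_1)}$. Every $L^Q(B_4)$ norm of $u-u_{B_4}$ with $Q<\infty$ is $O(E^{1/n})$. Interpolating $\nabla u$ between $L^q$ and $L^n$, we get $|\int\psi\mathcal J|\ls E^{1/n}T^{1-}$. As $E\le T^{1/2}$, \eqref{gaugeest} follows.
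\end{proof}

\section{Conservation of the flux in a neck}\label{neck}
We prove Proposition \ref{conserv}. No constant below depends on $\delta$, $j$ or $k$.

Put $\eta_j=\eta(2^j\cdot)$, so that $\eta_j-\eta_{j+1}$ is supported in $\cA_j$. Cover $\cA_j$ by a bounded number of balls $\frac12B_\iota$ centred in $\cA_j$, where $B_\iota$ has radius $2^{-j-8}$. Then $4B_\iota\subset\cA_j^*$. Proposition \ref{stop} applies to $B_\iota$ with $T_*=T_k$ and $\mu\ls\mu_j$. In particular,
\begin{equation}\label{crude}
|F_j-F_{j+1}|\ls\mu_j^{1+\gamma}+T_k^\kappa\qquad(2\le j\le J).
\end{equation}
Let $\ell=\lceil(1+1/s)\log_2(1/b)\rceil$. Then $\ell\to\infty$ and $\ell T_k^\kappa\to0$. By \eqref{neckdata} and \eqref{crude}, $F_j$ changes by $O(\delta^{1+\gamma})+o(1)$ over any $O(\ell)$ consecutive levels.

Let $J'\le J$ be maximal such that $|F_j|\ge1/2$ for $2\le j\le J'$. It suffices to prove the proposition with $J'$ in place of $J$, because \eqref{crude} then forces $J'=J$. We may assume that $J'\ge10\ell$.

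By the pigeonhole principle there are $j_1\in[2\ell,3\ell]$ and $j_2\in[J'-3\ell,J'-2\ell]$ such that $\sum_{|j-j_i|\le\sqrt\ell}\mu_j\to0$. In the blow-up at level $j_i$, the measure $\sigma$ is carried by the origin. Hence $\lambda=c^{(i)}\delta_0$ and $F_{j_i}\to c^{(i)}$, with $|c^{(i)}|\ge1/2$. We shall define numbers $\mathcal H_j$ such that, for a constant $C_*>0$,
\begin{equation}\label{poho}
|\mathcal H_{j_1}-\mathcal H_{j_2}|\ls\delta^{1+\gamma/2}+o(1),\qquad \mathcal H_{j_i}\to-C_*|c^{(i)}|^{p'} .
\end{equation}
This gives $\big||c^{(1)}|-|c^{(2)}|\big|\ls\delta^{1+\gamma/2}$, and the proposition follows.

In the rest of this section we put $v=u/b$ and normalize accordingly. Thus $w$, $\hat w$ are divided by $b$, and $V$, $\hat V$, $U$, $f$ are divided by $T_k$.

\subsection{The local energy}
Let $A(X)=|X|^{n-2}X$ and $W(X)=|X|^n/n$. The stress tensor
\[
S_{\alpha\beta}=|\nabla v|^{n-2}\partial_\alpha v\cdot\partial_\beta v-\delta_{\alpha\beta}W(\nabla v)
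\]
is trace free.

\begin{Lemma}\label{stat}
Rescale $B_\iota$ to $B_1$, and let $\xi$, $\omega$ be as in the proof of Proposition \ref{stop}. Then, for $Y\in C_c^\infty(B_1)$ and every $\beta$,
\[
\Big|\int\xi\sum_\alpha S_{\alpha\beta}\partial_\alpha Y\Big|\ls\omega\|Y\|_\infty .
\]
\end{Lemma}

\begin{proof}
We have $\cM|\nabla v|\ls1$ on $B_3\setminus\Sigma$. So $v$ agrees a.e. on this set with a map $\hat v$ whose Lipschitz constant is $O(1)$. By \eqref{good}, $\sum_i\int(1+|V|)|\nabla\chi_i|\ls\omega$. Thus $\xi\in W^{1,1}(B_2)$ and $\|\nabla\xi\|_1\ls\omega$. Letting $I\to\infty$ in the equation for $\xi_IV$, we find that the bounded field $\mathcal V=\xi V=\xi A(\nabla\hat v)$ satisfies
\[
-\dv\mathcal V=g:=\xi f+\sum_iV\nabla\chi_i\in L^1(B_2).
\]
By \eqref{eqL}, $\|g\cdot\partial_\beta\hat v\|_1\ls\omega$.

Let $\delta_h$ be the increment by $he_\beta$, and let $\partial^h=\delta_h/h$. Testing with $Y\partial^h\hat v$ gives
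\begin{equation}\label{dq}
\int Yg\cdot\partial^h\hat v=\int(\mathcal V\nabla Y)\cdot\partial^h\hat v+\int Y\xi\,\partial^hW(\nabla\hat v)-\frac1h\int Y\xi\,\mathcal B_h .
\end{equation}
Here $\mathcal B_h=\delta_hW(\nabla\hat v)-A(\nabla\hat v)\cdot\delta_h\nabla\hat v$. By convexity,
\[
0\le\xi\mathcal B_h\le\xi\,\delta_hA(\nabla\hat v)\cdot\delta_h\nabla\hat v\le\delta_h\mathcal V\cdot\delta_h\nabla\hat v+C|\delta_h\xi||\delta_h\nabla\hat v| .
\]
Take a cutoff $\tilde Y\ge|Y|$, and test the equation for $\delta_h\mathcal V$ with $\tilde Y\partial^h\hat v$. We obtain
\[
\frac1h\int|Y|\xi\mathcal B_h\ls\int_{\operatorname{supp}\tilde Y}\big(|\delta_hg|+|\delta_h\mathcal V|+|\partial^h\xi||\delta_h\nabla\hat v|\big).
\]
The right side tends to $0$ with $h$. For its last term, note that $\partial^h\xi$ converges in $L^1$, while $\delta_h\nabla\hat v$ is bounded and tends to $0$ in measure. So \eqref{dq} becomes, in the limit,
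\[
\int Yg\cdot\partial_\beta\hat v=\int(\mathcal V\nabla Y)\cdot\partial_\beta\hat v-\int(\xi\partial_\beta Y+Y\partial_\beta\xi)W(\nabla\hat v).
\]
The lemma follows.
\end{proof}

Let $\tilde S=S\,\one_{\{|x||\nabla v|\le\Lambda\}}$, with $\Lambda$ a large constant, and define
\[
\mathcal H_j=\int(\tilde Sx)\cdot\nabla\eta_j .
\]
On a rescaled ball $B_\iota$, the difference $\tilde S-\xi S$ is bounded and supported in $\bigcup8B^i$, a set of measure $O(\omega)$. As $\tilde S$ is trace free, Lemma \ref{stat} and a partition of unity give
\[
|\mathcal H_j-\mathcal H_{j+1}|=\Big|\int\tilde S\cdot\nabla\big((\eta_j-\eta_{j+1})x\big)\Big|\ls\mu_j^{1+\gamma}.
\]
This proves the first part of \eqref{poho}.

In the blow-up at level $j_i$ we have $\Phi/T_k\to0$ on balls away from the origin. By Lemma \ref{comparison} and \eqref{uhl}, $\nabla v\to\nabla v_\infty$ in $L^q_{loc}(\R^n\setminus\{0\})$. The limit is $n$-harmonic in $\R^n\setminus\{0\}$, and $|\nabla v_\infty|\ls1/|x|$.

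Let $v_0=-e\log|x|$, where $|S^{n-1}||e|^{n-2}e=c^{(i)}$. The field $A(\nabla v_\infty)-A(\nabla v_0)$ is divergence free in $\R^n\setminus\{0\}$ and has zero flux. Test it with $(\eta_j-\eta_l)(v_\infty-v_0)$, for $j<l$. Because the flux vanishes, we may subtract mean values in the two terms containing $\nabla\eta_j$ and $\nabla\eta_l$. Monotonicity and Poincar\'e's inequality then give
\[
\int(\eta_j-\eta_l)|\nabla(v_\infty-v_0)|^n\ls\|\nabla(v_\infty-v_0)\|_{L^n(\cA_j\cup\cA_l)} .
\]
The right side is bounded, so $\nabla(v_\infty-v_0)\in L^n(\R^n)$. Then the right side tends to $0$ as $j\to-\infty$ and $l\to+\infty$. Thus $\nabla v_\infty=\nabla v_0$. By dominated convergence, $\mathcal H_{j_i}\to-(1-\frac1n)|S^{n-1}||e|^n$. This proves \eqref{poho} in case (L).

\subsection{The nonlocal energy}
Here we replace $v$ by a smooth map. This is possible because $V$ stays away from zero on most of the neck.

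\medskip
{\bf $\bullet$ The profile of $V$.}
Consider a blow-up at a level $j\in[\ell,J'-\ell]$. By (S2) and Lemma \ref{blow}, $U$ converges in $L^r_{loc}$ to some $U_\infty$ with $DU_\infty=\lambda$ and $\fint_{B_R}|U_\infty|\ls R^{s-n}$. The Fourier transform of $U_\infty-I_s\lambda$ is supported at the origin. So this difference is a polynomial, and hence it is zero.

We also have $V-U\to0$ in $L^r_{loc}$, by \eqref{normal}. Indeed $\alpha$ is arbitrary, and $C_\alpha$ is multiplied by $O(2^{-js})$ after rescaling and normalization, because $M\ge1$. Thus
\begin{equation}\label{profile}
V\to I_s\lambda\quad\text{in }L^r_{loc}(\R^n).
\end{equation}
By \eqref{sharp} and \eqref{neckdata}, $|\lambda|(\R^n\setminus\{0\})\ls\delta$. Consequently, for large $k$ and all $j\in[\ell,J'-\ell]$,
\begin{equation}\label{nondeg}
2^{js}\int_{\cA_j^*}\big|V-c_sF_j|x|^{s-n}\big|\ls\delta,\qquad \tfrac12\le|F_j|\ls1 .
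\end{equation}
For small $\delta$ this implies $E(\cA_j^*)\gtrsim b^p$. Since $K_k'T_k^{-\theta}\ge1/E(\R^n)$, we get
\begin{equation}\label{mub}
\mu_j\gtrsim b^p .
\end{equation}

Next, in $B(0,1/4)$ we have $a_l\ls b$ for $l\ge0$, and $a_l\ls1$ for all $l$. By \eqref{osc}, the mean oscillation of $u$ on balls of radius $2^{-l}$ centred there is $\ls b+2^{-l}$. Let $j\ge\ell$ and rescale $B_\iota$ to $B_1$. As $u$ is bounded, the choice of $\ell$ gives
\begin{equation}\label{tailb}
\Tail(u-c)\ls b\qquad\text{for some }c=c_\iota\in\cN .
\end{equation}

\begin{Lemma}\label{smooth}
Let $\ell\le j\le J'-\ell$, rescale $B_\iota$ to $B_1$, and put $\epsilon=\mu_j^{1+\gamma}$. If $\delta$ is small and $k$ is large, there are maps $v_\iota$ and $w_\iota$, with $v_\iota-c/b$ and $w_\iota$ tame on $B_1$, such that
\begin{gather}
\|v-v_\iota\|_{L^1(B_1)}+\|w-w_\iota\|_{L^1(B_1)}+\big\|V-|w_\iota|^{p-2}w_\iota\big\|_{L^1(B_1)}\ls\epsilon^{1-},\label{sm1}\\
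\Big|\int V\cdot D(\zeta\,\partial_\beta v_\iota)\Big|\ls\epsilon^{1-}\|\zeta\|_{C^L}\qquad\text{for }\zeta\in C_c^\infty(B_1).\label{sm2}
\end{gather}
\end{Lemma}

\begin{proof}
Let $\hat u$ be the truncation from Proposition \ref{stop}, and let $\hat v=(\hat u-c)/b$. By \eqref{trunc} and \eqref{tailb}, $\hat v$ is bounded in $H^{s,Q}(B_{5/2})$ for every $Q<\infty$. Subscripts $1$ and $2$ will denote the components tangent and normal to $\cN$ at $c$. Put $\Gamma(z)=z-\pi(z)$ and
\[
h(z)=z_2-b^{-1}\Gamma(c+bz),\qquad \Pi(z)=\pi'(c+bz)-\pi'(c).
\]
On bounded sets, $h$, $\Pi$ and all their derivatives are $O(b)$.

The function $\Gamma(\hat u)$ vanishes outside $\Sigma$, so it equals $\sum\chi_i\Gamma(\hat u)$. Hence \eqref{cut} with $\tau=t$ gives
\begin{equation}\label{sysN}
\|\hat v_2-h(\hat v)\|_{H^{s,t}(B_2)}\ls\omega .
\end{equation}
For $\psi$ supported in $B_2$ with values in $T_c\cN$, \eqref{tang} reads
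\begin{equation}\label{sysT}
\int V_1\cdot D\psi=-\int V\cdot D(\Pi(\hat v)\psi)+O\big(\omega\|\psi\|_{H^{s,t'}}\big).
\end{equation}

\emph{Claim.} Suppose that $\hat v$ is $\epsilon_0$-regular in $H^{s,t}$ on a ball contained in $B_2$, where either $\epsilon_0=1$ or $\omega\le\epsilon_0\ls\omega+b^{1/2}$. Then $\hat v$ is $\epsilon_1$-regular on any smaller ball, where $\epsilon_1=b\,\epsilon_0^{1-\alpha}+\omega$ and $\alpha=1/(4p)$.

Write $\hat v=\bar v+v'$ for the given decomposition. We shrink the ball slightly at each of the following steps.

(1) By (S4), $h(\hat v)-h(\bar v)$ is $O(b\epsilon_0)$ in $H^{s,t}$. By \eqref{sysN} and (S2), $\hat v_2$ is $\epsilon_1$-regular in $H^{s,t}$ and $\hat w_2$ is $\epsilon_1$-regular in $L^t$.

(2) We have $V=\bar V+V'$, with $\bar V$ tame and $\|V'\|_t\ls\epsilon_0^{1-}$. This is trivial if $\epsilon_0=1$. Otherwise, $\hat w$ is $\epsilon_0$-regular in $L^t$ by (S2). By \eqref{nondeg} and \eqref{trunc}, its tame part $\bar w$ is close in $L^1$ to a tame function of modulus $\simeq1$. So $|\bar w|\simeq1$ if $\delta$ is small, and $\bar V=|\bar w|^{p-2}\bar w$ is tame. The bound on $V'$ follows from \eqref{trunc}, by interpolating $\hat w-\bar w$ between $L^t$ and $L^Q$ with $Q$ large.

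(3) Let $\zeta_0$ be a cutoff equal to $1$ near the support of $\psi$. The function $g=D(V-\zeta_0V')$ is tame on that support. By (S4) and (2),
\begin{align*}
\int V\cdot D(\Pi(\hat v)\psi)&=\int g\cdot\Pi(\hat v)\psi+\int\zeta_0V'\cdot D(\Pi(\hat v)\psi)\\
&=\int g\cdot\Pi(\bar v)\psi+O\big(b\,\epsilon_0^{1-}\|\psi\|_{H^{s,t'}}\big).
\end{align*}
So \eqref{sysT} shows that $DV_1$ is $\epsilon_1$-regular in $H^{-s,t}$. By (S2) and \eqref{trunc}, $V_1$ and $\hat V_1$ are $\epsilon_1$-regular in $L^t$.

(4) By strict convexity, $(z_1,z_2)\mapsto(|z|^{p-2}z_1,z_2)$ is a homeomorphism of $\R^m$ and a diffeomorphism away from $0$. Thus $\hat w_1=\Theta(\hat V_1,\hat w_2)$, where $\Theta$ is smooth away from $0$ and $|\Theta(z)|\ls1+|z|$. As in (2), the tame part of $(\hat V_1,\hat w_2)$ has modulus $\simeq1$. Therefore $\hat w_1$ is $\epsilon_1$-regular in $L^t$. By (S2), $\hat v_1$ is $\epsilon_1$-regular in $H^{s,t}$. The claim is proved.

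\smallskip
Note that $\epsilon_1\le b^{1/2}\epsilon_0+b^{2p}+\omega$. We start from $\epsilon_0=1$ and apply the claim $\lceil4p\rceil$ times. Then $\hat v$ is $(\omega+b^{2p})$-regular on $B_{3/2}$, and $\omega+b^{2p}\ls\epsilon$ by \eqref{omega} and \eqref{mub}. Let $\bar v$ and $\bar w$ be the final tame parts, and set $v_\iota=c/b+\bar v$ and $w_\iota=\bar w$. Then \eqref{sm1} follows from \eqref{trunc} and (2).

For \eqref{sm2}, put $\bar u=bv_\iota$ and $\psi=\zeta\partial_\beta v_\iota$. We have
\[
\psi=\pi'(\hat u)\psi+(\pi'(\bar u)-\pi'(\hat u))\psi+\zeta\,\partial_\beta\big(b^{-1}\Gamma(\bar u)\big).
\]
The first term is controlled by \eqref{tang}. The second is bounded in $H^{s,t'}$ and is $O(\epsilon)$ in $L^1$, so we can split $V$ as in (3). For the third, $b^{-1}\Gamma(\bar u)$ is tame, and it is $O(\epsilon)$ in $L^1$ because $\Gamma(u)=0$. So (S5) applies.
\end{proof}

{\bf $\bullet$ A smooth model of the neck.}
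We return to the variables in which the annuli $\cA_j$ were defined. Take cutoffs $\zeta_\iota$ adapted to the balls $B_\iota$ of levels $\ell\le j\le J'-\ell$, with sum $1$ on the corresponding annuli. Complete them to a partition of unity of $\R^n$ by an outer function $\zeta_{out}$ and an inner function $\zeta_{in}$. Let $c_{out}$ and $c_{in}$ be the means of $v$ on $B(0,2^{-\ell})$ and $B(0,2^{\ell-J'})$. Define
\[
\tilde v=\sum_\iota\zeta_\iota v_\iota+\zeta_{out}c_{out}+\zeta_{in}c_{in},\qquad \tilde w=D\tilde v,\qquad \tilde V=|\tilde w|^{p-2}\tilde w .
\]
The map $\tilde v$ is smooth, and it is constant near $0$ and near infinity. By \eqref{tailb}, $|\nabla^l\tilde v|\ls|x|^{-l}$ for $l\ge1$. Hence, by (S1), $|\nabla^l\tilde w|\ls|x|^{-s-l}$ for $l\ge0$. We set
\[
\mathcal H_j=\int\tilde V\cdot D(\eta_j\,x\cdot\nabla\tilde v).
\]

Put $\epsilon_j=\mu_j^{1+\gamma}$ for $\ell+5\le j\le J'-\ell-5$, and $\epsilon_j=1$ for all other $j\in\Z$. Let $\tilde\epsilon_j=\sum_i2^{-s|i-j|}\epsilon_i$. Rescale a ball $B_\iota$ of level $j$ to $B_1$. By \eqref{sm1}, \eqref{tailb} and (S1),
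\[
\Tail(v-\tilde v)\ls\tilde\epsilon_j^{\,1-}.
\]
It follows that $|\int(w-\tilde w)\psi|\ls\tilde\epsilon_j^{\,1-}\|\psi\|_{C^L}$ for $\psi\in C_c^\infty(B_1)$. By \eqref{sm1} and (S5), the tame functions $\tilde v-v_\iota$ and $\tilde w-w_\iota$ are $O(\tilde\epsilon_j^{\,1-})$, with all their derivatives, on smaller balls.

Let $f_j=(\eta_j-\eta_{j+1})\,x\cdot\nabla\tilde v$. Scaling back and using \eqref{sm1} and \eqref{sm2}, we obtain
\begin{equation}\label{glue}
2^{js}\int_{\cA_j}|V-\tilde V|+\Big|\int V\cdot Df_j\Big|\ls\tilde\epsilon_j^{\,1-}\qquad(j\ge2).
\end{equation}
When $\epsilon_j=1$, this follows directly from Lemma \ref{blow}(i) and the bounds on $\tilde v$. Since $|Df_j|\ls2^{js}(1+2^j|x|)^{-n-s}$, we conclude that
\[
|\mathcal H_j-\mathcal H_{j+1}|=\Big|\int\tilde V\cdot Df_j\Big|\ls\sum_{i\ge2}2^{-s|i-j|}\tilde\epsilon_i^{\,1-}+2^{-jn}.
\]
Sum over $j_1\le j<j_2$. The indices with $\epsilon_i=1$ are at distance at least $\ell-5$ from this range, so they contribute $o(1)$. The others contribute $\ls\sum\mu_i^{1+\gamma/2}\ls\delta^{1+\gamma/2}$. This is the first part of \eqref{poho}.

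\medskip
{\bf $\bullet$ The Pohozaev quantity at the two ends.}
We have $D(x\cdot\nabla\tilde v)=x\cdot\nabla\tilde w+s\tilde w$ and $sp=n$. An integration by parts gives
\[
\mathcal H_j=-\frac1p\int(x\cdot\nabla\eta_j)|\tilde w|^p+\int\tilde V\cdot[D,\eta_j](x\cdot\nabla\tilde v).
\]
Rescale so that the level $j_i$ becomes the level $0$. Then $|\tilde V|\ls|x|^{s-n}$. The commutator is $O((1+|x|)^{-n-s})$; near the origin, this is because it equals $D((\eta-1)\,x\cdot\nabla\tilde v)$.

By the choice of $j_i$, $\tilde\epsilon_j\to0$ when $j-j_i$ stays bounded. So \eqref{profile} and \eqref{glue} show that $\tilde w\to e|x|^{-s}$ away from $0$, where $|e|^{p-2}e=c_sc^{(i)}$. After subtracting constants, $\tilde v$ converges smoothly away from $0$. Its limit $v_\infty$ grows at most logarithmically and satisfies $Dv_\infty=e|x|^{-s}$. Therefore $x\cdot\nabla v_\infty=-c_s|S^{n-1}|e$. By dominated convergence,
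\[
\mathcal H_{j_i}\to\frac1p|S^{n-1}||e|^p-c_s|S^{n-1}|\,e\cdot c^{(i)}=-\Big(1-\frac1p\Big)|S^{n-1}||e|^p .
\]
This proves \eqref{poho} in case (F), and completes the proof of Proposition \ref{conserv}.\hfill$\Box$

\appendix
\section{Commutator estimates}\label{comm}
This appendix proves Proposition \ref{gauge}. Put
\[
o_j(x)=\sum_{k\in\Z}\min\{1,2^{k-j}\}\,a_k(x).
\]
We consider only points $x$ with $G(x)<\infty$ and $u_j(x)\to u(x)\in\cN$.

\begin{Lemma}\label{quad}
Let $Q(z,z',z'')$ be a smooth matrix valued function which vanishes when $z=z'=z''\in\cN$. Suppose that the functions $f_j$, $j\ge i$, satisfy the bounds \eqref{LP} at $x$ for $l\le L$ and $i\le k\le j$, with numbers $e_j$ in place of $a_j(x)$. Suppose also that either $i=-\infty$, or all $f_j$ are supported in $B(x,2^{3-i})$. Then $h_j=Q(u(x),u_j,u_{j+1})f_j$ satisfy
\[
\sum_{j\ge i}|Dh_j(x)|\ls\sum_{j\ge i}2^{js}e_jo_j(x).
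\]
\end{Lemma}

\begin{proof}
Write $Q_j=Q(u(x),u_j,u_{j+1})$, so that $|Q_j|\ls|u(x)-u_j|+|u(x)-u_{j+1}|$. By \eqref{LP}, $|\nabla^lQ_j|\ls2^{jl}o_j(x)$ on $B(x,2^{3-j})$ for $0\le l\le L$. Hence the part of $h_j$ localized to this ball contributes $O(2^{js}e_jo_j)$.

For $k\le j$ and $y\in B(x,2^{3-k})$ we have $|Q_j(y)|\ls o_k(x)+\sum_{l\ge k}|\Delta_lu(y)|$. The quadratic mean of this function on the ball is $O(o_k(x))$, by \eqref{LP}. By (S1) and the Cauchy--Schwarz inequality, the region $|y-x|\simeq2^{-k}$ contributes $O(2^{ks}2^{(k-j)s}e_ko_k)$. It remains to sum over $j\ge k$.
\end{proof}

Let $A\ge\sup_{k\ge0}a_k(x)+\sum_{k<0}2^ka_k(x)$, and let $j_0\ge0$ be the first integer with $2^{-j_0s}G(x)\le A$. Then $o_j\ls A(1+j_0-j)$ for $0\le j\le j_0$, and $o_j\ls A2^{-(j-j_0)\min\{s,1\}/2}$ for $j\ge j_0$. Using $a_j\le A$ for $j<j_0$ and $a_j\ls2^{-js}G$ for $j\ge j_0$, we get, for every $\alpha\in(0,1)$,
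\begin{equation}\label{hed}
\sum_{j\ge0}2^{js}a_jo_j\ls AG,\qquad \sum_{j\ge0}o_j\ls A+A^{1-\alpha}G^\alpha .
\end{equation}
For $j<0$ we use the bound $o_j\ls1+|j|+G^{1/2}$.

Let $d_j=\sum_{l\le L}2^{-jl}|\nabla^l\Delta_ju|$. By the Littlewood--Paley inequality, $\|(\sum4^{js}d_j^2)^{1/2}\|_p\ls\|w\|_p$.

\medskip
{\bf $\bullet$ Estimate of the normal part of $w$ in case (F).}
We have $u=\pi(u)$, and $D(\pi(u_j))\to0$ uniformly as $j\to-\infty$. By (S6), $w=\sum_jD(\pi(u_{j+1})-\pi(u_j))$ in $L^p$. Apply Lemma \ref{quad} with $f_j=\Delta_ju$ and
\[
Q=P^\perp(z)\int_0^1\pi'(z'+\tau(z''-z'))\,d\tau .
\]
With \eqref{hed}, this gives
\begin{equation}\label{normal2}
|P^\perp(u)w|\ls AG+A'(1+G^{1/2}),\qquad A'=\sum_{j<0}2^{js}(1+|j|)a_j\ls1 .
\end{equation}
Since $\sup_xa_j(x)\to0$ as $j\to\infty$, a dilation makes $A$ uniformly small. Scaling back and using Young's inequality gives \eqref{normal}.

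\medskip
{\bf $\bullet$ Construction of a tangent test function.}
Rescale $B(x,\rho)$ to $B_1$, and let $b=T^{1/(p-1)}$. On $B_3$ we have $a_k\ls E^{1/p}+b$ for $k\ge0$, and $a_k\ls\min\{1,2^{-ks}b\}$ for $k<0$. Since $E\le T^{1/2}$, we may take $A\simeq T^{\kappa_2}$ for some $\kappa_2>0$, with $A'+T^{\kappa_0}\ls A$. By \eqref{osc}, $u_j$ is close to $\cN$ on $B_3$ for all $j\ge0$. So $P_j=P(u_j)$ is an orthogonal projection there.

Let $\psi\in\cT(0,1)$, and let $\zeta$ be adapted to $B_2$ with $\zeta=1$ on $B_1$. Put $\psi_0=\zeta S_1\psi$ and $\psi_j=\zeta\Delta_j\psi$ for $j\ge1$. Then $\sum\psi_j=\psi$ and $|\nabla^l\psi_j|\ls2^{jl}2^{-j(s-n/r')}$. Define
\[
\varphi_0=0,\qquad \varphi_{j+1}=P_{j+1}(\varphi_j+\psi_j).
\]
As $|P_j|\le1$ in operator norm, induction on $l$ gives $|\nabla^l\varphi_j|\ls2^{jl}$. The sequence converges to $\varphi=N+Y$, where
\[
N=\sum_{j\ge0}(P_{j+1}-P_j)P_j\varphi_j,\qquad Y=\sum_{j\ge0}P_{j+1}\psi_j .
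\]
The limit is bounded and supported in $B_2$, and $\varphi=P(u)\varphi$.

The derivatives of order $l\le L$ of the $j$-th term of $N$ are $O(2^{jl}d_j\one_{B_2})$. On $B_2$, the part of $w$ outside $B_4$ contributes $O(2^{-j(s+1)}b)$ to $d_j$. Hence (S6) gives $\|DN\|_\tau\ls\|w\|_{L^\tau(B_4)}+b$ for $\tau=q,p$. In the same way $Y\in H^{s,r'}$. So $\varphi$ is admissible in \eqref{eq}. The maximal theorem gives the same bounds for $G$:
\begin{equation}\label{Gb}
\|DN\|_q+\|G\|_{L^q(B_3)}\ls b,\qquad \|DN\|_p^p+\|G\|_{L^p(B_3)}^p\ls E+b^p .
\end{equation}

Near $\cN$ we have $P\,P'[\,\cdot\,]\,P=0$. So Lemma \ref{quad} applies to $P(u(x))N$, with $f_j=\Delta_ju\otimes\varphi_j$ and
\[
Q=P(z)\int_0^1P'(z'+\tau(z''-z'))\,d\tau\,P(z').
\]
It also applies to $Y-P(u(x))\psi$, with $f_j=\psi_j$, $Q=P(z'')-P(z)$ and $e_j=2^{-js}G_\psi(x)$. Here $G_\psi=1+(\cM|D\psi|^2)^{1/2}$ is bounded in $L^{r'}(B_3)$. By \eqref{hed}, on $B_3$,
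\begin{equation}\label{two}
|P(u)DN|\ls AG,\qquad |DY-P(u)D\psi|\ls G_\psi(A+A^{1-\alpha}G^\alpha).
\end{equation}

{\bf $\bullet$ Proof of \eqref{gaugeest}.}
By \eqref{eq}, $-\int U\cdot D\psi=\int V\cdot(D\varphi-P(u)D\psi)$. On $B_3$, the last integrand is
\[
V\cdot P(u)DN+P^\perp(u)V\cdot DN+V\cdot(DY-P(u)D\psi).
\]
By \eqref{two} and \eqref{Gb}, the integral of the first term is $O(A(E+b^p))$.

The second term vanishes in case (L). In case (F), by \eqref{normal2}, it is $\ls A\,G^{p-2}(1+G)|DN|$. By \eqref{Gb}, its integral is $O(A(E+T))$.

For the third term, interpolation between the two bounds in \eqref{Gb} gives
\[
\|G^{p-1+\alpha}\|_{L^r(B_3)}\ls T^{1-\alpha r/(p-q)}
\]
for small $\alpha$. So its integral is $\ls AT+A^{1-\alpha}T^{1-\alpha r/(p-q)}\ls T^{1+\kappa_2/2}$, if $\alpha$ is small enough.

Outside $B_3$ the integrand vanishes in case (L). In case (F), let $c$ be as in \eqref{tails}. By (S1),
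\[
|D\varphi-P(u)D\psi|(x)\ls|x|^{-n-s}\big(\|N\|_1+\|Y-P(c)\psi\|_1+|u(x)-c|\big).
\]
Here $\|N\|_1\ls b$, and $\|Y-P(c)\psi\|_1\ls\sup_j\|u_{j+1}-c\|_{L^1(B_2)}\ls A$. By \eqref{tails}, this region contributes $O(AT)$. We obtain \eqref{gaugeest} with $\kappa=\min\{\kappa_2/2,\kappa_0,1/2\}$.\hfill$\Box$

\section{Comparison with $n$-harmonic functions}\label{approx}
Recall that $A(X)=|X|^{n-2}X$. We use two classical facts about vector valued weak solutions $h\in W^{1,n}(B_1)$ of $\dv A(\nabla h)=0$. First, by \cite{Uh}, there is $\alpha_0>0$ such that
\begin{equation}\label{uhl}
\|\nabla h\|_{C^{0,\alpha_0}(B_{1/2})}\ls\|\nabla h\|_{L^n(B_1)} .
\end{equation}
Second, if $h-z\in W_0^{1,n}(B_1)$, then $\|\nabla h\|_{Q}\ls\|\nabla z\|_{Q}$ for all $Q\ge n$ close enough to $n$. This is global higher integrability; see \cite[Chapter 6]{Giu}.

\begin{Lemma}\label{comparison}
Let $q<n$ be close enough to $n$, and let $r=q/(n-1)$ and $0<\delta\ls1$. Suppose that $v\in W^{1,n}(B_4,\R^m)$ satisfies $\|\nabla v\|_q\ls1$ and
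\[
\Big|\int A(\nabla v)\cdot\nabla\psi\Big|\le\delta\|\nabla\psi\|_{r'}\qquad\text{for all }\psi\in W_0^{1,r'}(B_4).
\]
Then there is a solution $h$ of $\dv A(\nabla h)=0$ in $B_1$ with $\|\nabla h\|_n\ls1$ and $\|\nabla v-\nabla h\|_{L^q(B_1)}\ls\delta^{1/n}$.
\end{Lemma}

\begin{proof}
We may assume that $v$ has mean zero. Let $z=\zeta v$, where $\zeta$ is adapted to $B_3$ and $\zeta=1$ on $B_2$. For a Lipschitz map $\varphi$ with mean zero on $B_4$,
\begin{align*}
\int A(\nabla z)\cdot\nabla\varphi={}&\int A(\nabla v)\cdot\nabla(\zeta^{n-1}\varphi)-\int A(\nabla v)\cdot(\varphi\otimes\nabla\zeta^{n-1})\\
&+\int\big(A(\nabla z)-\zeta^{n-1}A(\nabla v)\big)\cdot\nabla\varphi .
\end{align*}
The field in the last integral is $O(|v|(|v|+|\nabla v|)^{n-2})$. As $q\to n$ we have $r'\to n$. So the Sobolev inequality and the Hahn--Banach theorem show that
\[
\int A(\nabla z)\cdot\nabla\varphi=\int g\cdot\nabla\varphi\quad\text{for all Lipschitz }\varphi,
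\]
where $g=g_1+g_2$ is supported in $B_4$, $\|g_1\|_r\ls\delta$ and $\|g_2\|_{r'/(n-1)}\ls1$.

Let $G=\cM|\nabla z|$ in this proof. For $\tau>0$, let $z_\tau$ be a $C\tau$-Lipschitz map which agrees with $z$ a.e. on $\{G\le\tau\}$. Testing with $z_\tau$ gives
\begin{equation}\label{lewis}
\Big|\int_{\{G\le\tau\}}(|\nabla z|^n-g\cdot\nabla z)\Big|\ls\tau\int_{\{G>\tau\}}(G^{n-1}+|g|).
\end{equation}
Define $\Lambda$ by $\Lambda^{r'-q}=\delta^{-r}$, and put
\[
e(\tau)=\min\{(\tau/\Lambda)^{r'-n},(\tau/\Lambda)^{q-n}\},\qquad \Psi(\tau)=\tau^ne(\tau).
\]
Then $\tau|e'|\le\nu e$, where $\nu=\max\{r'-n,n-q\}$ is small. Multiply the expression inside the absolute value in \eqref{lewis} by $-e'(\tau)$, and integrate over $\tau>0$. This gives
\[
\int|\nabla z|^ne(G)\ls\nu\int\Psi(G)+\int|g|\,G\,e(G).
\]
The maximal inequality $\int\Psi(G)\ls\int\Psi(|\nabla z|)$ holds uniformly in $\Lambda$ and in $\nu\le1/2$. For $0<\alpha<1$ we also have the pointwise bounds
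\[
\Psi(|\nabla z|)\le\alpha\Psi(G)+\alpha^{-1}|\nabla z|^ne(G),\qquad |g|\,G\,e(G)\le\alpha\Psi(G)+C_\alpha\Psi(|g|^{1/(n-1)}).
\]
Since $\int\Psi(G)\le\int G^n<\infty$, for small $\nu$ we can absorb, and we obtain
\[
\int\Psi(G)\ls\int\Psi(|g|^{1/(n-1)})\ls\Lambda^{n-q}\delta^r+\Lambda^{n-r'}=2\Lambda^{n-r'} .
\]
Thus $\int_{\{G\le\Lambda\}}G^{r'}\ls1$ and $\int_{\{G>\Lambda\}}G^q\ls\delta^r$. Consequently
\[
\|\nabla z_\Lambda\|_{r'}\ls1,\qquad \|\nabla z-\nabla z_\Lambda\|_q^{n-1}+\|A(\nabla z)-A(\nabla z_\Lambda)\|_r\ls\delta .
\]
Let $h$ solve $\dv A(\nabla h)=0$ in $B_1$ with boundary values $z_\Lambda$. Then $\|\nabla h\|_{r'}\ls1$, so $z_\Lambda-h$ is an admissible test function. By monotonicity,
\[
\|\nabla z_\Lambda-\nabla h\|_{L^n(B_1)}^n\ls\int_{B_1}A(\nabla z_\Lambda)\cdot\nabla(z_\Lambda-h)\ls\delta .\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{pot} in case (L)]
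Put $m(\rho)=M(x,\rho)^{1/(n-1)}$, and apply Lemma \ref{comparison} on $B(x,\rho)$ with $\delta\simeq\Phi/T$. With \eqref{uhl}, for $0<\vartheta\le1/8$ and $B=B(x,\vartheta\rho)$ we get
\begin{align}
m(\vartheta\rho)&\ls m(\rho)\big(1+\vartheta^{-n/q}(\Phi/T)^{1/n}\big),\label{it1}\\
\Big(\fint_B|\nabla u-(\nabla u)_B|^q\Big)^{1/q}&\ls m(\rho)\big(\vartheta^{\alpha_0}+\vartheta^{-n/q}(\Phi/T)^{1/n}\big).\label{it2}
\end{align}
By \eqref{it1}, $T(x,\vartheta\rho)\le C\vartheta^{n-1}T+C_\vartheta T^{1/n}\Phi^{1-1/n}$. Young's inequality gives (a).

For (b), normalize $\rho_0=T_*=1$. Then $m(\rho)(\Phi/T)^{1/n}\ls\rho^{\varepsilon/n}(1+m(\rho))$ for the radii in the hypothesis. Take $\vartheta=\rho^{\alpha}$ with $\alpha=\varepsilon q/(2n^2)$. Then \eqref{it1} gives $1+m(\rho^{1+\alpha})\le C(1+m(\rho))$. Hence $m(\rho)\ls(\log(2/\rho))^C$ for $\rho_1\le\rho\le1$. By \eqref{it2}, the $L^q$ mean oscillation of $\nabla u$ on $B(x,\rho)$ is then bounded by a positive power of $\rho$ in this range. Summing over dyadic radii gives $m(\rho)\ls1$.
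\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AF} E. Acerbi, N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984).
\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. 72 (1993).
\bibitem{DL} F. Da Lio, \emph{Fractional harmonic maps into manifolds in odd dimension $n>1$}, arXiv:1012.2741.
\bibitem{DLR1} F. Da Lio, T. Rivi\`ere, \emph{Three-term commutator estimates and the regularity of $1/2$-harmonic maps into spheres}, Anal. PDE 4 (2011).
\bibitem{DLR2} F. Da Lio, T. Rivi\`ere, \emph{Sub-criticality of non-local Schr\"odinger systems with antisymmetric potentials and applications to half-harmonic maps}, Adv. Math. 227 (2011).
\bibitem{DS1} F. Da Lio, A. Schikorra, \emph{$n/p$-harmonic maps: regularity for the sphere case}, arXiv:1202.1151.
\bibitem{DS2} F. Da Lio, A. Schikorra, \emph{On regularity theory for $n/p$-harmonic maps into manifolds}, Nonlinear Anal. 165 (2017); arXiv:1709.02329.
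\bibitem{DHM} G. Dolzmann, N. Hungerb\"uhler, S. M\"uller, \emph{Uniqueness and maximal regularity for nonlinear elliptic systems of $n$-Laplace type with measure valued right hand side}, J. Reine Angew. Math. 520 (2000).
\bibitem{DF} F. Duzaar, M. Fuchs, \emph{On removable singularities of $p$-harmonic maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).
\bibitem{Giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.
\bibitem{Hed} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972).
\bibitem{Hel} F. H\'elein, \emph{Harmonic Maps, Conservation Laws and Moving Frames}, Cambridge University Press, 2002.
\bibitem{Kol} S. Kolasi\'nski, \emph{Regularity for $H$-systems of bounded distortion}, arXiv:2610.06441.
\bibitem{KM} T. Kuusi, G. Mingione, \emph{Vectorial nonlinear potential theory}, J. Eur. Math. Soc. 20 (2018).
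\bibitem{Lew} J. L. Lewis, \emph{On very weak solutions of certain elliptic systems}, Comm. Partial Differential Equations 18 (1993).
\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, part 1}, Rev. Mat. Iberoamericana 1 (1985).
\bibitem{MS1} D. Martino, A. Schikorra, \emph{Regularizing properties of $n$-Laplace systems with antisymmetric potentials in Lorentz spaces}, arXiv:2305.05961.
\bibitem{MS2} D. Martino, A. Schikorra, \emph{Non-regularizing properties of $n$-Laplace systems with antisymmetric potentials in critical Lebesgue spaces}, arXiv:2608.23105.
\bibitem{MPS} M. Mi\'skiewicz, B. Petraszczuk, P. Strzelecki, \emph{Regularity for solutions of $H$-systems and $n$-harmonic maps with $n/2$ square integrable derivatives}, Nonlinear Anal. 232 (2023).
\bibitem{Riv} T. Rivi\`ere, \emph{Conservation laws for conformally invariant variational problems}, Invent. Math. 168 (2007).
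\bibitem{RS} T. Runst, W. Sickel, \emph{Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations}, de Gruyter, 1996.
\bibitem{SU} J. Sacks, K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981).
\bibitem{Sch} A. Schikorra, \emph{$\varepsilon$-regularity for systems involving non-local, antisymmetric operators}, arXiv:1205.2852.
\bibitem{SS} A. Schikorra, P. Strzelecki, \emph{Invitation to $H$-systems in higher dimensions: known results, new facts, and related open problems}, EMS Surv. Math. Sci. 4 (2017).
\bibitem{Sg} D. Schlagenhauf, \emph{A discontinuous solution of the critical $n$-Laplace system with antisymmetric potential}, arXiv:2608.24393.
\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{TW} T. Toro, C. Wang, \emph{Compactness properties of weakly $p$-harmonic maps into homogeneous spaces}, Indiana Univ. Math. J. 44 (1995).
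\bibitem{Uh} K. Uhlenbeck, \emph{Regularity for a class of non-linear elliptic systems}, Acta Math. 138 (1977).
\end{thebibliography}
\end{document}
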